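\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\D}{\Delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fS}{\mathfrak{S}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}

\begin{document}

\title[Rational points on quadric bundles]{Density of rational points on quadric bundles of bidegree $(1,2)$}
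\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45 (11G35, 11P55, 14G05)}

\begin{abstract}
Let $n\ge3$. We prove the Manin--Peyre conjecture, with an explicit thin exceptional set, for every smooth hypersurface of bidegree $(1,2)$ in $\PP^{n-1}\times\PP^{n-1}$ defined over $\Q$. One ingredient is an upper bound for the number of zeros of an arbitrary non-singular quadratic form, with explicit dependence on its coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge3$ and a vector $\bQ=(Q_1,\dots,Q_n)$ of integral quadratic forms in $n$ variables. The equation
$$
Q_\x(\y):=x_1Q_1(\y)+\cdots+x_nQ_n(\y)=0
$$
defines a hypersurface $\cX\subset\PP^{n-1}\times\PP^{n-1}$ of bidegree $(1,2)$, and every such hypersurface over $\Q$ arises in this way. We assume that $\cX$ is smooth. Equivalently, the $Q_i$ have no common zero in $\PP^{n-1}(\overline\Q)$, since at a common zero $\y$ their gradients would be orthogonal to $\y$, and so linearly dependent. Then $\cX$ is a Fano variety of dimension $2n-3$ and Picard rank $2$. An anticanonical height is $|\x|^{n-1}|\y|^{n-2}$, where $\x,\y\in\Z^n$ are primitive and $|\cdot|$ is the Euclidean norm.

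Let $\D_Q$ and $\|Q\|$ be the determinant and operator norm of the Hessian matrix of a quadratic form $Q$, and put $\D(\x)=\D_{Q_\x}$. Call $Q$ \emph{admissible} if $\D_Q\ne0$ and, when $n=4$, $\D_Q$ is not a square. The points of $\cX(\Q)$ at which $Q_\x$ is not admissible form a thin set. Let $N_\cX(B)$ count the remaining points of height at most $B$. The conjecture of Manin and Peyre \cite{FMT,Pey,Pey2} predicts that $N_\cX(B)$ is asymptotic to a specific multiple of $B\log B$.

Previous work on this prediction concerns the diagonal case $Q_i=y_i^2$. There it has been confirmed by Browning and Heath-Brown \cite{duke} for $n=4$, and by Wang \cite{Wang} for $n\ge7$. For $n=3$, Le Boudec \cite{LB} found the order of magnitude, and an asymptotic formula was regarded as far out of reach (see \cite[\S1]{BBS}). For non-diagonal equations in many variables, Hochfilzer \cite{Hoch} has counted solutions in boxes. Related quadric bundles over smaller bases are studied in \cite{BBH,BV,HBL}. We settle the problem for every $n$ and every $\bQ$.

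\begin{theorem}\label{main}
Let $n\ge3$ and let $\cX\subset\PP^{n-1}\times\PP^{n-1}$ be any smooth hypersurface of bidegree $(1,2)$ over $\Q$. Then
$$
N_\cX(B)\sim c_\cX B\log B
$$
as $B\to\infty$, where $c_\cX$ is the constant predicted by Peyre.
\end{theorem}

For $n=3$ these are Fano threefolds of family 2-24 in the Mori--Mukai list. The constant is
$$
c_\cX=\frac{\omega\,\mathfrak J\,\g}{4(n-2)\zeta(n-1)\zeta(n)},\qquad \mathfrak J=\int_{S^{n-1}}\frac{d\y}{|\bQ(\y)|}.
$$
Here $\omega$ is the volume of the unit ball in $\R^{n-1}$, and $\g=\prod_p\g_p$ is the mean value, over primitive $\y$, of the bounded function $\gcd(Q_1(\y),\dots,Q_n(\y))$. Indeed $\cX$ is a projective bundle over $\PP^{n-1}$, its effective cone constant is $1/((n-1)(n-2))$, its real density is $(n-1)\omega\mathfrak J/4$, and its $p$-adic density, with convergence factor, is $\g_p(1-p^{1-n})(1-p^{-n})$.

The proof depends on understanding
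$$
N(Q;B)=\#\{\y\in\Z^n \text{ primitive}:\ Q(\y)=0,\ |\y|\le B\}
$$
uniformly in $Q$. Heath-Brown \cite[Theorem 2]{annal} has shown that
\begin{equation}\label{hb}
N(Q;B)\ll_{n,\ve}B^{n-2+\ve}
\end{equation}
whenever $Q$ has rank at least $3$. Browning \cite{Br} sought bounds that improve as the coefficients of a diagonal form grow, and the case $n=4$ is treated in \cite{qpub,da,BV}. We need a bound that remains useful for every fibre of $\cX$, however degenerate. Let $H_2(Q)$ be the product of the two largest singular values of the Hessian matrix, divided by the greatest common divisor of its $2\times2$ minors.

\begin{theorem}\label{upper}
Let $n\ge5$ and let $Q$ be a non-singular integral quadratic form in $n$ variables. For $B\ge1$ we have
$$
N(Q;B)\ll_{n,\ve}(\|Q\|B)^\ve\Big(\frac{B^{n-2}}{H_2(Q)^{1/2}}+B^{n-2-2/(n-1)}\Big).
$$
\end{theorem}

The common divisor cannot be omitted. For $n\ge6$ and a prime $p$, the form $(p^2+1)y_1^2+p^2(y_2^2+\cdots+y_{n-1}^2-y_n^2)$ has $\asymp B^{n-2}/p$ zeros as $B\to\infty$, as one sees by putting $y_1=pt$. Thus the first term of \cite[Theorem 1]{Br} also needs a factor of this kind. We make no use of that theorem.

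As in \cite{duke,LB}, we count along the linear fibres of $\cX$ when $|\y|<|\x|^{(n-1)/2}$, and along the quadric fibres otherwise. Without diagonal structure, both ranges are controlled by cutting the quadrics into suitably chosen conics. When $n=3$ there is a further difficulty. Averaging the leading constants of the conics leads to a twisted divisor sum over the values of a ternary cubic form, in which the moduli reach exactly the limit of Poisson summation. We pass this limit by identifying the dual sums with Artin $L$-functions attached to the fibres of $\bQ:\PP^2\to\PP^2$.

Implied constants may depend on $n$, on $\bQ$, on fixed weight functions and on the small parameters $\ve,\eta,\theta$, but never on a variable form $Q$. In expressions $O(\eta)$, $O(\theta)$ and in exponents $O(1)$ they do not depend on the small parameters. The positive numbers $\ve$ and $\delta$ may change from line to line, with $\ve$ arbitrarily small. We write $k^\square$ for the square-full part of $|k|$, and $\E$, $\Pr$ for the Haar integral and measure on $\Z_p^n$. As usual $e(t)=e^{2\pi it}$ and $e_q(t)=e(t/q)$.

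\section{Preliminaries}

We record six propositions and deduce Theorem \ref{main} from them.

Primitive sublattices of $\Z^n$ of rank $2$ and $3$ will be called \emph{lines} and \emph{planes}. Let $Q$ have Hessian matrix $M$, and let $V\subseteq\Z^n$ be a primitive sublattice. Write $\mu_j(V)$ for the product of the $j$ largest singular values of the bilinear form $M$ on $V\otimes\R$, and $D_j(V)$ for the greatest common divisor of the $j\times j$ minors of its Gram matrix on a basis of $V$. Put $H_j=\mu_j/D_j$. When $V=\Z^n$ we write $H_j(Q)$, and so on. Singular values and elementary divisors show that $H_2^2\ge H_1H_3$. Moreover $H_j(Q)\ge1$ whenever it is defined.

Let $z(Q)\in[1,\infty]$ be the least norm of a non-trivial integer zero of $Q$. We measure the degeneracy of $Q$ by
$$
\beta(Q)=\frac{\|Q\|^n}{|\D_Q|}\times
\begin{cases}
\D_Q^\square\max\{1,\|Q\|/z(Q)\},&n=3,\\
\D_Q^\square,&n=4,\\
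D_{n-1}(Q),&n\ge5,
\end{cases}
$$
with $\beta(Q)=\infty$ if $Q$ is singular. Let $\sigma_p(Q)$ be the usual $p$-adic density of zeros, and let $\sigma_\infty(Q)$ be the real density in the unit ball. For admissible $Q$ put
$$
c(Q)=\begin{cases}
\frac12\sigma_\infty(Q)\prod_p(1-p^{-1})\sigma_p(Q),&n=3,\\
\zeta(n-2)^{-1}\sigma_\infty(Q)\prod_p\sigma_p(Q),&n\ge4.
\end{cases}
$$

Let $\cG$ be the set of primitive $\x$ with $Q_\x$ admissible, and let $\cG(X)$ be its subset with $|\x|\le X$. A set of integer vectors of norm $O(X)$ is \emph{sparse} if it has $O(X^{n-\delta})$ elements for some fixed $\delta>0$.

\begin{pro}\label{P1}
If $Y\ge X^{(n-1)/2}$ and $\cE\subseteq\cG(X)$, then
$$
\sum_{\x\in\cE}N(Q_\x;Y)\ll X^{n-1}Y^{n-2+\ve}(\#\cE/X^n)^{1/4}.
$$
\end{pro}

\begin{pro}\label{P2}
For each $\eta>0$, the set of $\x\in\Z^n$ with $|\x|\le X$ and $\beta(Q_\x)>X^\eta$ is sparse.
\end{pro}

\begin{pro}\label{P3}
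If $X^{(n-1)/2}\le Y\le X^{n^2}$, then $\sum_{\x\in\cG(X)}N(Q_\x;Y)\ll X^{n-1}Y^{n-2}$.
\end{pro}

For primitive $\y$, the lattice $\Lambda_\y=\{\x\in\Z^n:Q_\x(\y)=0\}$ has determinant $|\bQ(\y)|/\gcd(\bQ(\y))\asymp|\y|^2$. Let $L_\y(X)$ be the number of its elements of norm at most $X$.

\begin{pro}\label{P4}
The sum of $L_\y(Y^{2/(n-1)})$ over primitive $\y$ with $|\y|\le Y$ is $O(Y^n)$ if $n\ge4$, and $O(Y^{3+\ve})$ if $n=3$.
\end{pro}

\begin{pro}\label{P5}
Let $Q$ be admissible, let $B\ge\|Q\|^{(n-1)/2}$ and let $\theta>0$. Then
$$
|N(Q;B)-c(Q)B^{n-2}|\le\theta c(Q)B^{n-2}+O\Big(\beta(Q)^{O(1)}\frac{B^{n-2+\ve}}{\|Q\|}\Big(\frac{\|Q\|^{(n-1)/2}}{B}\Big)^{1/2}\Big).
$$
\end{pro}

\begin{pro}\label{P6}
We have $\sum_{\x\in\cG(X)}c(Q_\x)\sim4c_\cX X^{n-1}$. Any sparse set contributes $O(X^{n-1-\delta})$ to this sum.
\end{pro}

We will use two standard facts. First, a lattice with successive minima $\lambda_i$ has $\asymp\max_{j\ge0}X^j/(\lambda_1\cdots\lambda_j)$ vectors of norm at most $X$. If it has rank $2$ and determinant $d$, then $O(1+X^2/d)$ of these are primitive. Second, let $f$ be an integer polynomial of bounded degree, with coefficients at most $H$, which is not a constant multiple of a square. In a box with sides between $S$ and $H$, the proportion of integer points at which $f$ is a square (possibly zero) is
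\begin{equation}\label{sq}
O(H^\ve S^{-1/2}).
\end{equation}
This follows from the large sieve \cite[Chapter 12]{Serre}. Indeed $f$ takes non-residue values on a positive proportion of classes modulo each large prime not dividing a certain non-zero integer of size $H^{O(1)}$.

\begin{proof}[Deduction of Theorem \ref{main}]
The number $4N_\cX(B)$ counts pairs with $\x\in\cG$, $\y$ primitive, $Q_\x(\y)=0$ and $|\x|^{n-1}|\y|^{n-2}\le B$. Put $X_0=B^{2/(n(n-1))}$ and $Y_0=B^{1/n}$, and fix a small $\eta>0$. Let $N_1$ count the pairs with $|\y|\le Y_0B^{-\eta}$, and $N_2$ those with $|\x|\le X_0B^{-\eta}$. By Proposition \ref{P3}, only $O(B)$ pairs are counted by both.

The pairs counted by neither lie in $O(1+\eta\log B)$ regions $|\x|\le X$, $|\y|\le Y$, with $X^{n-1}Y^{n-2}\ll B$. Each region contains $O(B)$ pairs. If $Y\ge X^{(n-1)/2}$ this is Proposition \ref{P3}. Otherwise put $Z=Y^{2/(n-1)}$. For $n\ge4$ we combine $L_\y(X)\ll(X/Z)^{n-1}L_\y(Z)$ with Proposition \ref{P4}. For $n=3$ each $\y$ accounts for $O(1+X^2/|\y|^2)$ primitive $\x$. Hence
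\begin{equation}\label{split}
4N_\cX(B)=N_1+N_2+O(\eta B\log B)+O(B).
\end{equation}

To estimate $N_1$, let $Y/2<|\y|\le Y\le Y_0B^{-\eta}$. Put $X=(B/|\y|^{n-2})^{1/(n-1)}$ and $Z=Y^{2/(n-1)}$, so that $(X/Z)^{n-1}\asymp B/Y^n$ and $Z/X\ll B^{-\eta}$. By M\"obius inversion, the number of primitive $\x\in\Lambda_\y$ with $|\x|\le X$ is $\omega X^{n-1}/(\zeta(n-1)\det\Lambda_\y)$, with an error
$$
\ll\log B\sum_{1\le j\le n-2}\frac{X^j}{\lambda_1\cdots\lambda_j}\ll(X/Z)^{n-2}L_\y(Z)\log B.
$$
These errors total $O(B^{1-\eta+\ve})$, by Proposition \ref{P4}.

We must remove the $\x\notin\cG$. If $\lambda_{n-1}>X$, all of them are covered by the same error term. The form $\D$ is square-free, by Lemma \ref{geom} below. By Bertini's theorem so is its restriction to $\Lambda_\y$, unless $\y$ lies on a fixed proper subvariety. Such $\y$ contribute $O(\sum B/|\y|^n)=O(B)$. For the others we apply \eqref{sq} in a reduced basis, and find that we remove $O(B^{1+\ve}Y^{-n}(\lambda_{n-1}/X)^{1/2})$ vectors. Since $L_\y(Z)\gg Z^{n-2}/(\lambda_1\cdots\lambda_{n-2})\gg\lambda_{n-1}/Z$, the total is $O(B^{1-\eta/2+\ve})$. The function $\gcd(\bQ(\y))$ is periodic on primitive vectors, so
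$$
N_1=\frac{\omega B}{\zeta(n-1)}\sum_\y\frac{\gcd(\bQ(\y))}{|\y|^{n-2}|\bQ(\y)|}+O(B)\sim4c_\cX(n-2)\Big(\frac1n-\eta\Big)B\log B.
$$

To estimate $N_2$, let $X/2<|\x|\le X\le X_0B^{-\eta}$, and put $Y=(B/|\x|^{n-1})^{1/(n-2)}$. Then $Y\ge X^{(n-1)/2}B^\eta$ and $\|Q_\x\|\asymp X$. Let $\eta'$ be a small multiple of $\eta$. For those $\x$ with $\beta(Q_\x)\le B^{\eta'}$, the final error terms in Proposition \ref{P5} total $O(B^{1-\eta/3})$. Since $\beta(Q_\x)\ll X^{O(1)}$, other $\x$ occur only if $X\gg B^\delta$. By Propositions \ref{P1}, \ref{P2} and \ref{P6}, they contribute $O(B^{1-\delta})$ both to $N_2$ and to the sum of the main terms. Letting $\theta\to0$ and using partial summation, we obtain
$$
N_2\sim B\sum_{\x\in\cG(X_0B^{-\eta})}\frac{c(Q_\x)}{|\x|^{n-1}}\sim4c_\cX\Big(\frac2n-(n-1)\eta\Big)B\log B.
$$
The theorem follows on letting $\eta\to0$ in \eqref{split}.
\end{proof}

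\section{Auxiliary estimates}

Let $R$ be six times the modulus of the resultant of $Q_1,\dots,Q_n$.

\begin{lemma}\label{geom}
Work over an algebraically closed field in which $R\ne0$. Let $V$ be a subspace of dimension $k$.
\begin{enumerate}
\item The linear map $\x\mapsto Q_\x|_V$ has rank at least $k$.
\item If $Q_\x|_V$ has corank $j\ge1$, the gradients at $\x$ of its minors of order $k-j+1$ span a space of dimension at least $j$.
\end{enumerate}
Hence the corank is at least $j$ only in codimension at least $j$, and $\det(Q_\x|_V)$ is a non-zero square-free form in $\x$.
\end{lemma}

\begin{proof}
Fewer than $k$ forms have a common non-trivial zero on $V$, which gives (1). For (2), let $W$ be the radical, and put the matrix in block form $\operatorname{diag}(M_0,0)$. The differentials of the minors containing $M_0$ are $\det M_0$ times the entries of the map $\x'\mapsto Q_{\x'}|_W$. Now apply (1) to $W$.
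\end{proof}

\begin{lemma}\label{one}
Let $f\in\Z[t]$ have degree $k\ge1$ and leading coefficient $a$. The number of integers $t$ with $d\mid f(t)$ and $|f(t)|\le dU$ is
$\ll_k d^\ve\big(1+(U\gcd(a,d)/|a|)^{1/k}\big)$.
\end{lemma}

\begin{proof}
The integer $t$ is within $(dU/|a|)^{1/k}$ of a complex root of $f$. If $p^e\|d$, it is also within $p$-adic distance $|p^e/a|_p^{1/k}$ of a root in $\overline\Q_p$. Thus it lies in one of $O(d^\ve)$ classes to a modulus at least $(d/\gcd(a,d))^{1/k}$.
\end{proof}

The next result is a variant of Ekedahl's sieve \cite{Ek}.

\begin{lemma}\label{ek}
Let $f_1,\dots,f_r$ be fixed integral forms of degree $k$ without a common factor. The number of $\x\in\Z^n$ with $|\x|\le X$ and $\rho\max_i|f_i(\x)|\le X^k\gcd_i f_i(\x)$ is $O(X^{n+\ve}(\rho^{-1/k}+X^{-1}))$.
\end{lemma}

\begin{proof}
Take two coprime integral combinations $f,g$ of the $f_i$. After a unimodular substitution both contain the monomial $x_1^k$. Their resultant with respect to $x_1$ vanishes for $O(X^{n-2})$ choices of $x_2,\dots,x_n$. For any other choice it is divisible by $d=\gcd_i f_i(\x)$, leaving $O(X^\ve)$ values of $d$. Apply Lemma \ref{one} to $f$.
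\end{proof}

In particular, fixed coprime forms have a common divisor exceeding $X^\eta$ only on a sparse set. (If their degrees differ, take suitable powers.)

\begin{lemma}\label{mom}
Summing over $\x\in\Z^n$ with $|\x|\le X$ and $\D(\x)\ne0$, we have
$\sum H_2(Q_\x)^{-2/3}\ll X^{n-4/3+\ve}$. If $n=4$, then also $\sum H_3(Q_\x)^{-1/3}\ll X^{3+\ve}$.
\end{lemma}

\begin{proof}
The second bound follows from Lemmas \ref{geom} and \ref{ek}, since $H_3\ge1$.

For the first, note that $H_2$ is invariant under scaling. We may therefore assume that $\x$ is primitive and $|\x|\asymp X$. Then $H_2\ge H_1^{1/2}\gg X^{1/2}$. It suffices to show that $H_2\le X^2/\rho$ for only $O(X^{n+\ve}(\rho^{-1}+X^{-1}))$ vectors.

By Lemma \ref{geom}, the $2\times2$ minors have finitely many common projective zeros, and at each of them some minor has non-zero gradient. In the proof of Lemma \ref{ek} we can thus arrange that $f'=\partial f/\partial x_1$ vanishes at none of these points. The Nullstellensatz gives $\gcd(d,f'(\x))\ll1$ and $\mu_2(Q_\x)+X|f'(\x)|\gg X^2$. Given $d$ and $x_2,\dots,x_n$, the variable $x_1$ is therefore confined to $O(d^\ve)$ classes modulo $d$, and to $O(1)$ intervals of length $O(dX/\rho)$. This gives the required count.
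\end{proof}

We also need a result in which the box is bounded and the coefficients are not. A one-variable interpolation argument of the same kind appears in \cite[Lemma 4.1]{HL}.

\begin{lemma}\label{gen}
Let $f_1,\dots,f_r\in\Z[t_1,\dots,t_s]$ have no common factor over $\Q$, where $r,s$ and the degrees are bounded. Suppose that their coefficients are at most $H\ge2$ in modulus, and have greatest common divisor $g$. Then
$0<\gcd_i f_i(\mathbf t)\ll_K gH^\ve$
for all but $O_\ve(K^{s-1})$ integer points $\mathbf t\in[1,K]^s$.
\end{lemma}

\begin{proof}
We may assume that $g=1$. Let $s=1$, and let $k$ bound the degrees. Each $d_t=\gcd_i f_i(t)$ divides a fixed positive integer $P\le H^{O(1)}$. By interpolation, the greatest common divisor of any $k+1$ of the $d_t$ divides an integer depending only on $K$. Hence $\prod_{t\le K}d_t\ll_KP^k$, which leaves $O(1/\ve)$ exceptions.

For $s>1$, apply induction to the coefficients of the $f_i$ as polynomials in $t_s$. For all but $O_\ve(K^{s-2})$ values of $(t_1,\dots,t_{s-1})$, the specialised polynomials have common content $O_K(H^\ve)$ and, by a resultant, no common factor. The case $s=1$ then applies.
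\end{proof}

\begin{lemma}\label{lat}
There are $O(h^n)$ lines of determinant at most $h$. Only $O(h^{n-1/2})$ of them lie on a fixed proper subvariety of the Grassmannian. If $n\ge5$, $\bc$ is primitive and $T\gg|\bc|^{n-3}$, then $\bc^\perp=\{\y\in\Z^n:\bc.\y=0\}$ contains $O(T^{n-1}/|\bc|^3)$ planes of determinant at most $T$.
\end{lemma}

\begin{proof}
We count bases, in the manner of Schmidt \cite{Sch}. A lattice with minima of dyadic sizes $s_1\le s_2\le\cdots$ has $\gg\prod_{i<j}s_j/s_i$ bases whose $i$th vector has norm $O(s_i)$. So there are $O(s_1^{n+1}s_2^{n-1})$ lines with given sizes, and a polynomial condition saves a factor $s_1$. Summation over $s_1s_2\ll h$ proves the first two claims.

Put $C=|\bc|$. Then $\bc^\perp$ has $O(s^{n-1}/C+s^{n-2})$ vectors of norm at most $s$, for $s\ge1$. The number of planes with given sizes is thus
$$
\ll C^{-3}(s_1s_2s_3)^{n-1}(s_1/s_3)^2\prod_{i\le3}(1+C/s_i).
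$$
The last two factors together are $O(s_1/s_3)$ if $s_2\ge C$, and $O((s_1/s_2)(C/s_3)^2)$ if $s_2<C\le s_3$. These cases sum to $O(T^{n-1}/C^3)$. The case $s_3<C$ gives $O(T^{n-2})$, which is acceptable for $n\ge6$.

For $n=5$, the planes correspond to vectors of norm at most $T/C$ in the dual of $\bc^\perp$. This dual has rank $4$ and determinant $1/C$, and is generated by vectors of norm at most $1$. Hence there are $O(T^4/C^3)$ such vectors.
\end{proof}

\section{Estimating $N(Q;B)$}

In this section $Q$ is any non-singular integral form. Let $\Pi$ be a plane on which the Gram determinant $P$ is non-zero. For odd $p$, put $\chi(p)=1$ or $-1$ if $Q|_\Pi$ has rank $2$ modulo $p$ and is, respectively, reducible or irreducible over $\F_p$. Otherwise put $\chi(p)=0$. Let $r(\Pi)=\prod_{p^e\|P}r_p$, where $r_p=1+\chi(p)$ if $e=1$ and $p$ is odd, and $r_p=e+1$ in all other cases. Write $N(\Pi;B)$ for the contribution to $N(Q;B)$ from $\y\in\Pi$.

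\begin{lemma}\label{conic}
We have
$$
N(\Pi;B)\ll r(\Pi)\log\Big(\frac{2\|Q\|^3}{\mu_3(\Pi)}\Big)\Big(1+\frac{B}{\det\Pi}\Big(\frac{D_2(\Pi)^\square}{\mu_2(\Pi)}\Big)^{1/2}\Big).
$$
\end{lemma}

\begin{proof}
This combines results of Browning and Heath-Brown. By \cite[Lemma 2.6]{da}, the primitive zeros lie in $O(r(\Pi))$ sublattices of $\Pi$, each of index $\gg|P|(D_2^\square)^{-3/2}$. Let the singular values be $a_1\ge a_2\ge a_3$. By the proof of \cite[Lemma 2.2]{da}, the real zeros of norm at most $B$ lie in $O(\log(2a_2/a_3))$ centred ellipsoids, each of volume $O(B^3a_3(a_1a_2)^{-1/2})$. By \cite[Lemmas 2.4 and 2.5]{da}, a lattice of determinant $d$ and an ellipsoid of volume $v$ have $O(1+(v/d)^{1/3})$ primitive zeros in common. It remains to note that $|P|=a_1a_2a_3(\det\Pi)^2$.
\end{proof}

We will need two remarks on minors. If $V$ has rank $n-1$, the expansion of a bordered determinant gives
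\begin{equation}\label{border}
D_j(V)\mid D_{j+2}(Q),\qquad\mu_{j+2}(Q)\ll\|Q\|^2\mu_j(V).
\end{equation}
Next, polarisation expresses $24$ times any $2\times2$ minor as an integral combination of Gram determinants of pairs of vectors. Hence, for any $V$, the greatest common divisor of these Gram determinants is $O(D_2(V))$, and their supremum in modulus over real unit vectors is $\asymp\mu_2(V)$.

\begin{lemma}\label{slice}
Let $n\ge4$ and $B\ge1$. For each primitive $\bc$ with $|\bc|\ll B^{1/(n-1)}$ there are weights $m_\bc(\Pi)\ge0$, independent of $Q$ and supported on planes $\Pi\subseteq\bc^\perp$ of determinant $O(B)$, such that
\begin{equation}\label{wts}
\sum_\Pi m_\bc(\Pi)\ll\frac{B^{n-3}}{|\bc|^3},\qquad\sum_\Pi\frac{m_\bc(\Pi)}{\det\Pi}\ll\frac{B^{n-4}}{|\bc|},
\end{equation}
and
$$
N(Q;B)-N(Q;B/2)\ll B^{n/(n-1)}+B^2\mathcal L(Q;B)+\sum_\bc\sum_\Pi{}^{*}\,m_\bc(\Pi)N(\Pi;B).
$$
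The star restricts to planes on which $Q$ is non-singular and
\begin{equation}\label{star}
\mu_2(\Pi)\gg\mu_2(\bc^\perp),\qquad D_2(\Pi)\ll(\|Q\|B)^\ve D_2(\bc^\perp).
\end{equation}
Here $\mathcal L=0$ if $n\ge5$. If $n=4$, then $\mathcal L(Q;B)=\sum1/\det\ell$, over the lines with $Q|_\ell=0$ and $\det\ell\le B^2$.
\end{lemma}

\begin{proof}
Let $\y$ be a primitive zero with $B/2<|\y|\le B$. Let $\bc$ be a shortest non-zero vector of $\y^\perp$, and put $V=\bc^\perp$ and $C=|\bc|\ll B^{1/(n-1)}$.

For $n=4$ we take $m_\bc(V)=1$, as in \cite{qpub,da}. If $Q|_V$ is singular, its rational zeros form a point or lie on two lines. This accounts for the first two terms.

Let $n\ge5$, so that $Q|_V$ has rank at least $3$. If $\y$ lies in its radical, then $M\y$ is parallel to $\bc$, which happens for $O(B^{n/(n-1)})$ vectors $\y$. Suppose otherwise. Let $\Gamma$ be the projection of $V$ orthogonal to $\y$. It has rank $n-2$ and determinant $\asymp C/B$. Its dual is the projection of $\y^\perp$ orthogonal to $\bc$, whose non-zero vectors have norm $\gg C$ by the choice of $\bc$. Hence $\Gamma$ has a reduced basis of vectors of norm $O(1/C)$. Lift this basis to vectors of $V$ of norm $O(B)$, and extend the lift linearly to $\z\mapsto\tilde\z$.

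For $\z,\z'\in\Gamma$, regard the Gram matrix of $\y,\tilde\z,\tilde\z'$ as a matrix of polynomials in the coordinates of $\z,\z'$. Its determinant is not identically zero. Its $2\times2$ minors have no common factor, since they include $-(\y^TM\tilde\z)^2$ and $-(\y^TM\tilde\z')^2$. Their common content is $O(D_2(V))$, since any two vectors of $V$ lie in some lattice $\langle\y,\tilde\z,\tilde\z'\rangle$.

In the same way, some $2\times2$ minor of the Gram matrix of $\y/|\y|,\z,\z'$ has supremum $\gg\mu_2(V)$ over real $\z,\z'$ of norm at most $1$. Since it has bounded degree, its modulus is $\gg\mu_2(V)$ on a ball of radius $\gg1$ in this region. Dilate the ball by $K'/C$, where $K'$ is large in terms of $K$, and $K$ is large in terms of $\ve$. Pack it with cubes of side $K$ in the coordinates of $\Gamma^2$, and apply Lemma \ref{gen} to each cube, with $H=(2\|Q\|B)^{O(1)}$. We obtain $\gg(B/C^{n-1})^2$ pairs $(\z,\z')$ for which the plane $\Pi$ through $\y,\tilde\z,\tilde\z'$ is non-singular and satisfies \eqref{star}.

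These planes have $\det\Pi\ll T:=B/C^2$. They also have $\det\Pi\gg C^{n-3}$, since their orthogonal lattices lie in $\y^\perp$. Each arises from $O((T/\det\Pi)^2)$ pairs. Therefore
$$
\sum_{\Pi\ni\y}{}^{*}\,C^{2n-6}(\det\Pi)^{-2}\gg1.
$$
We take $m_\bc(\Pi)$ to be the summand when $C^{n-3}\ll\det\Pi\ll T$, and zero otherwise. Then \eqref{wts} follows from Lemma \ref{lat}.
\end{proof}

\begin{lemma}\label{cavg}
Let $n\ge4$ and $C,\rho\ge1$. The number of primitive $\bc$ with $|\bc|\le C$ and $H_2(\bc^\perp)\le H_2(Q)/\rho$ is $O(\|Q\|^\ve C^2(1+C\rho^{-1/2})^{n-2})$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{gen} to the Gram determinant of two variable vectors and to the constant $\D_Q$, on a cube where the former is large. This produces $\e_1,\e_2\in\Z^n$ of bounded norm whose Gram determinant $a$ satisfies $|a|\gg\mu_2(Q)$ and $\gcd(a,\D_Q)\ll\|Q\|^\ve D_2(Q)$. Extend them to a basis of $\Q^n$ using coordinate vectors, and put $c_j=\bc.\e_j\ll C$.

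Fix $c_1,c_2$ and $d=D_2(\bc^\perp)$, which divides $\D_Q$ by \eqref{border}. For $j\ge3$ the bivector
$$
c_j\,\e_1\wedge\e_2-c_2\,\e_1\wedge\e_j+c_1\,\e_2\wedge\e_j
$$
lies in $\bigwedge^2\bc^\perp$. The value of the quadratic form $\bigwedge^2M$ on it is a quadratic polynomial in $c_j$ with leading coefficient $a$. This value is divisible by $d$, and is $O(dC^2H_2(Q)/\rho)$. Lemma \ref{one} leaves $O(\|Q\|^\ve(1+C\rho^{-1/2}))$ choices for each $c_j$.
\end{proof}

A dyadic summation over $\rho$ shows that, for any set of primitive $\bc$ with $|\bc|\le C$,
$$
\sum_\bc H_2(\bc^\perp)^{-1/2}\ll(\|Q\|C)^\ve\Big(C^nH_2(Q)^{-1/2}+C^2\max_\bc H_2(\bc^\perp)^{-1/2}\Big).
$$
The maximum is $O(C)$, because $\bigwedge^2\bc^\perp$ is spanned over $\Q$ by integral bivectors of norm $O(C)$. If $n=4$ and $Q$ is non-singular on $\bc^\perp$, then $H_3(\bc^\perp)=|\bc|^{-2}$, and \eqref{border} gives the alternative bound
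$$
H_2(\bc^\perp)^2\ge H_1(\bc^\perp)H_3(\bc^\perp)\gg H_3(Q)\|Q\|^{-2}C^{-2}.
$$
By Lemmas \ref{conic} and \ref{slice}, each $\bc$ contributes
$\ll(\|Q\|B)^\ve B^{n-3}(|\bc|^{-3}+|\bc|^{-1}H_2(\bc^\perp)^{-1/2})$.
Summing over $\bc$ and over dyadic ranges of $|\y|$, we obtain
\begin{equation}\label{all}
N(Q;B)\ll(\|Q\|B)^\ve\big(B^{n-2}H_2(Q)^{-1/2}+B^{n-2-2/(n-1)}+E\big),
\end{equation}
where $E=0$ unless $n=4$, in which case
$$
E=B^{3/2}\|Q\|^{1/2}H_3(Q)^{-1/4}+B^2\mathcal L(Q;B).
$$
For $n=3$, \eqref{all} follows directly from Lemma \ref{conic}. This proves Theorem \ref{upper}. An admissible quadric surface contains no rational line, so Proposition \ref{P1} follows from \eqref{all}, Lemma \ref{mom} and H\"older's inequality.

\section{Estimating $\beta(Q_\x)$}

We prove Proposition \ref{P2}. We may take $\eta$ small. Since $\beta(kQ)\le k^{O(1)}\beta(Q)$, we may also take $\x$ primitive. The set with $|\D(\x)|<X^{n-\eta}$ is sparse, by Lemma \ref{one}. So is the set with $D_{n-1}(Q_\x)>X^\eta$, by Lemmas \ref{geom} and \ref{ek}. If $n=3$, the number of $\x$ with $z(Q_\x)\le X^{1-\eta}$ is
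$$
\ll\sum_{0<|\y|\le X^{1-\eta}}(1+X^2/|\y|^2)\ll X^{3-\eta}.
$$
It remains to treat those $\x$ with $\D(\x)^\square>X^\eta$, when $n=3$ or $4$.

Choose coordinates in which $\D$ contains $x_1^n$. Then $\D'=\partial\D/\partial x_1$ is coprime to $\D$, so we may assume that $\gcd(\D(\x),\D'(\x))\le X^{\eta/10}$. We have $k^2\mid\D(\x)$ for some $k>X^{\eta/3}$. For each $p$, the integer $x_1$ is within $p$-adic distance $|\D(\x)/\D'(\x)|_p$ of a root of $\D(t,x_2,\dots,x_n)$. Given $k,x_2,\dots,x_n$, it therefore lies in $O(X^{\eta/10+\ve})$ classes modulo $k^2$. Thus the range $X^{\eta/3}<k\le X^{1-\eta}$ yields a sparse set. If $k$ has no divisor in this range, then $p^2\mid\D(\x)$ for a prime $p>X^{1-2\eta}$.

Suppose first that $p\le X^{n/(n-1)-\eta}$. By Minkowski's theorem, $\x$ lies on a line $\ell$ with $\det\ell\ll h=X^{(n-2)/(n-1)}$. By Lemma \ref{lat}, the lines on which $\D$ is not square-free contribute $O(X^2h^{n-3/2})=O(X^nh^{-1/2})$ vectors. On the other lines we follow Greaves \cite{Gr}. In a reduced basis, one of the first two coefficients of $\D|_\ell$ is non-zero and $O(h^{n/2})=O(X^{4/3})$. So $p^2$ does not divide $\D|_\ell$ identically, and $\x$ lies in one of $O(1)$ sublattices of index $p$. The index can be taken to be $p^2$, except for the $O(1)$ primes in our range that divide the discriminant of $\D|_\ell$. The total is
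$$
\ll\sum_\ell\Big(X^{n/(n-1)-\eta}+\frac{X^{1+2\eta}}{\det\ell}\Big)\ll X^{n-\eta}.
$$

Now let $p>X^{n/(n-1)-\eta}$. As $p\nmid\D'(\x)$, some irreducible factor $F$ of $\D$ has $F(\x)=ap^2$. If $\deg F\le3$, then $|a|\ll X^{1/3+2\eta}$, and it suffices to apply \eqref{sq} to each $aF$. We are left with the case in which $n=4$, $\D$ is irreducible over $\Q$, and $\D(\x)=ap^2$ with $0<|a|\ll X^{4/3+2\eta}$.

We use the square sieve \cite{square}. Let $d$ be the product of the primes dividing $a$. Each $d$ arises from $O(X^\ve)$ values of $a$. Fix a non-negative Schwartz majorant $w$ of the unit ball, with $\hat w$ compactly supported. For each $a$ the number of $\x$ is
$$
\ll X^{\ve-2\eta}\sum_{l,l'}\Big|\sum_{\x:\,d\mid\D(\x)}w(\x/X)\Big(\frac{\D(\x)}{ll'}\Big)\Big|,
$$
where $l,l'\nmid a$ run over primes in $(X^\eta,2X^\eta]$. Apply Poisson summation. By Weil's bound the zero frequency gives $O(X^{4-\eta+\ve}/d)$, which is acceptable. For $d\asymp U$ the other frequencies give
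\begin{equation}\label{freq}
\ll X^{4+\ve}\sum_{0<|\bv|\ll V}\prod_{q\mid d}|T_q(\bv)|,\qquad T_q(\bv)=q^{-4}\sum_{\substack{\x\in\F_q^4\\\D(\x)=0}}e_q(\bv.\x),
\end{equation}
where $q$ is prime and $V=UX^{2\eta-1}$.

Let $S\subset\PP^3$ be the surface $\D=0$. Then
$q^4T_q(\bv)=1+q\,\#(S\cap\bv^\perp)(\F_q)-\#S(\F_q)$.
Write the points of $\bv^\perp$ as $A\bv$, with $A$ a variable skew-symmetric matrix. Let $g(\bv)$ be the greatest common divisor of the coefficients of $\D(A\bv)$ as a polynomial in $A$. These coefficients are coprime quartic forms in $\bv$, and $g(\bv)\ne0$ because $\D$ is irreducible. We always have $T_q(\bv)\ll q^{-2}\gcd(q,g(\bv))$. By Bertini's theorem there is a non-zero form $G$ such that, when $q\nmid G(\bv)$, the geometric components of $S$ meet $\bv^\perp$ in distinct irreducible curves. The Lang--Weil estimate then gives $T_q(\bv)\ll q^{-5/2}$.

Consequently the sum of $\prod_{q\mid d}|T_q(\bv)|$ over $d\asymp U$ is always $O(X^\ve U^{-1})$, and it is $O(X^\ve U^{-3/2}g(\bv))$ if $G(\bv)\ne0$. By Lemma \ref{ek}, all but $O(V^{4-1/16+\ve})$ vectors have $G(\bv)\ne0$ and $g(\bv)\le V^{1/4}$. So \eqref{freq} contributes
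$$
\ll X^{4+\ve}U^{-1}V^{4-1/16}\ll X^{4-1/48+O(\eta)}.
$$
This proves Proposition \ref{P2}.

\section{Derivation of Proposition \ref{P3}}

Fix a small $\eta>0$. By Propositions \ref{P1} and \ref{P2} we may assume that $|\x|\ge X^{1-\eta}$ and $\beta(Q_\x)\le X^\eta$. We apply Lemma \ref{slice} with $\ve$ small, or take $\Pi=\Z^3$ if $n=3$. By \eqref{border} and \eqref{star}, the planes that occur satisfy
\begin{equation}\label{tame}
P(\x)\ne0,\qquad D_2^\square\le X^{O(\eta)},\qquad\mu_2\ge X^{2-O(\eta)},
\end{equation}
where $P,D_2,\mu_j$ now refer to $Q_\x|_\Pi$. Put
$$
f(\x)=r(\Pi)(D_2^\square)^{1/2}=\prod_pf_p(\x),\qquad f_\infty(\x)=X\mu_2^{-1/2}\log(2+X^3/\mu_3).
$$
We will show that, uniformly for $\det\Pi\ll X^{n^2}$,
\begin{equation}\label{shiu}
\sum_{|\x|\le X,\ \eqref{tame}}f(\x)f_\infty(\x)\ll X^n.
\end{equation}
By Lemma \ref{conic} the sum of $N(\Pi;B)$ over these $\x$ is then $O(X^n+X^{n-1}B/\det\Pi)$. In view of \eqref{wts}, the total is $O(X^nY^{n-2-2/(n-1)}+X^{n-1}Y^{n-2})$, as required.

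We begin with local estimates, all uniform in $\Pi$. By Lemma \ref{geom}, $P$ is a non-zero cubic form, and each principal $2\times2$ minor is a quadratic form of rank at least $2$. This holds modulo every $p\nmid R$. At the remaining places it holds uniformly, by compactness of the Grassmannian. Hence $\Pr(p^e\mid P)\ll p^{-e/3}$ and $\Pr(p^j\mid D_2)\ll jp^{-j}$. Likewise the proportion of real $\x\ll X$ with $\mu_2\le t_2X^2$ and $\mu_3\le t_3X^3$ is
\begin{equation}\label{real}
\ll\min\{t_2^{9/10},t_3^{1/3}\}\le t_2^{3/5}t_3^{1/9}.
\end{equation}
Lemma \ref{geom} also gives $\Pr(p^2\mid P)\ll p^{-2}$ and $\Pr(p^2\mid D_2)\ll p^{-3}$. Indeed corank $j$ modulo $p$ has probability $O(p^{-j})$, and a non-vanishing gradient saves a further factor $p$. Together these bounds yield
$\E(f_p1_{p^2\mid P})\ll p^{-3/2}$.

For $p\nmid R$, each point of $\PP^2(\F_p)$ lies on the conic $Q_\x|_\Pi=0$ with probability $1/p$. The conic has $p+1+p\chi(p)$ points unless the form vanishes identically, which has probability at most $p^{-3}$. Thus $\E\chi(p)\ll p^{-2}$, and so
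\begin{equation}\label{mean}
\E f_p=1+O(p^{-3/2}).
\end{equation}

We now show that $f$, restricted to \eqref{tame}, has bounded mean on any cube of side $X^{1/2}$ meeting $|\x|\le X$. The method is that of Erd\H os and Shiu \cite{Shiu}. Put $z=X^{1/20}$. The sum of $s^{1/10}\Pr(s\mid P)$ over square-full $s$ is bounded. So the $\x$ for which $P(\x)$ has a square-full divisor in $(z^{1/4},z^3]$ form a proportion $O(z^{-1/40})$ of the cube. We may discard them, since $f\ll X^{O(\eta)}$.

For the other $\x$ write $|P(\x)|=sab$. Here $s\le z^{1/4}$ is the product of the $p^e\|P(\x)$ with $p\le z$ and $e\ge2$. The square-free number $a$ is formed by multiplying the remaining prime factors, in increasing order, for as long as the product is at most $z$. Put $j=1$ if $b$ has no prime factor up to $z^{1/2}$. Otherwise the least prime factor of $b$ lies in $(z^{1/(j+1)},z^{1/j}]$ for some $j\ge2$, and then $a>z^{1/2}$ and $a$ is $z^{1/j}$-smooth. In all cases $b$ has $O(j)$ prime factors and is coprime to $D_2^\square$. Hence $f\le C^j\prod_{p\mid sa}f_p$ for a constant $C$.

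The last product depends only on $\x$ modulo $(sa)^2$. In each residue class, an upper bound sieve shows that the condition on $b$ holds with frequency
$$
\ll\prod_{p\le z^{1/j},\ p\nmid Rsa}\big(1-\Pr(p\mid P)\big).
$$
For $j\ge2$ we insert the factor $e^{-Kj/2}a^{Kj/\log z}\ge1$, where $K$ is a large constant. Summing over $s$ and $a$, we find that a given $j$ contributes
$$
\ll_KC^je^{-Kj/2}\prod_{p\le z^{1/j}}\Big(1+O(p^{-3/2})+O_K\Big(\frac{j\log p}{p\log z}\Big)\Big)\ll_KC^je^{-Kj/2}
$$
to the mean, by \eqref{mean}. The sum over $j$ converges.

Finally we sort the $\x$ by the dyadic sizes of $t_2=\mu_2/X^2$ and $t_3=\max\{\mu_3/X^3,X^{-1/2}\}$. Since $\mu_3\ge(\det\Pi)^{-2}$, we have $f_\infty\ll t_2^{-1/2}\log(2+1/t_3)$. On a cube of side $X^{1/2}$, the quantities $t_2,t_3$ vary by bounded factors. Thus \eqref{real} bounds the total volume of the relevant cubes, and summation over $t_2,t_3$ gives \eqref{shiu}.

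\section{Derivation of Proposition \ref{P4}}

Put $Z=Y^{2/(n-1)}$, so that $Y^n=Z^{n-1}Y^{n-2}$. The sum to be estimated is
\begin{equation}\label{lsum}
\ll Y^n+\sum_{|\x|\le Z,\ \x\text{ primitive}}\frac Z{|\x|}N(Q_\x;Y).
\end{equation}

By Lemma \ref{geom}, the $\x$ for which $Q_\x$ has rank at most $2$ form an affine variety of dimension at most $2$. Those with $Q_\x$ irreducible over $\Q$ contribute $O(Z^2Y^{n-2})$. Otherwise $\y$ is a zero of a primitive linear factor $L$ of $Q_\x$, and $|L|\ll|\x|$. By Lemma \ref{geom}(1), $L$ determines $\pm\x$. The possible $L$ lie on a projective variety of dimension at most $1$, so $O(T^2)$ of them have $|L|\le T$. They contribute
$$
\ll\sum_L\frac Z{|L|}\cdot\frac{Y^{n-1}}{|L|}\ll ZY^{n-1}\log2Y,
$$
which is acceptable.

Now let the rank be at least $3$, and let $|\x|\asymp X$. The range $X\le Z^{1/n}$ is acceptable by \eqref{hb}. For $Z^{1/n}<X\le Z$ it suffices to show that $\sum N(Q_\x;Y)\ll X^{n-1}Y^{n-2}$. Proposition \ref{P3} deals with $\x\in\cG$. This completes the case $n=3$, and leaves two kinds of $\x$ when $n\ge4$.

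\subsection*{Singular forms} By \eqref{hb} we may ignore any $O(X^{n-1-\delta})$ vectors. An irreducible non-linear factor of $\D$ has $O(X^{n-3/2+\ve})$ zeros \cite[\S13.1]{Serre}. So we may assume that $\x$ lies in a fixed rational hyperplane contained in $\D=0$. At a general point of this hyperplane the corank is $1$, and $\nabla\D$ is proportional to $\bQ(\mathbf k)$, where $\mathbf k$ spans the radical. Since $\bQ$ defines a finite morphism, $\mathbf k$ is constant up to scalars.

After a fixed substitution we may therefore write $Q_\x=Q'_\x(y_1,\dots,y_{n-1})$ on this hyperplane. The forms $Q'_\x$ have no common zero, by Lemma \ref{geom}(1) applied to the lines through $\mathbf k$. Thus our earlier results apply to them, with $n-1$ in place of $n$. Outside $O(X^{n-1-\delta})$ vectors, $Q'_\x$ is admissible, $H_2(Q'_\x)\gg X^{1/2}$, and $z(Q'_\x)\ge X^{1/2}$ if $n=4$. Summing \eqref{all} over multiples of primitive zeros, we see that $Q'_\x$ has $O(Y^{n-3-\delta})$ integer zeros of norm $O(Y)$. Hence $N(Q_\x;Y)\ll Y^{n-2-\delta}$, which suffices.

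\subsection*{Square discriminants} Let $n=4$ and let $\D(\x)$ be a non-zero square. By \eqref{sq} there are $O(X^{7/2+\ve})$ such $\x$. By \eqref{all}, Lemma \ref{mom} and H\"older's inequality, it remains to show that $\sum_\x\mathcal L(Q_\x;Y)\ll X^{3-\delta}$.

Apply Lemma \ref{gen} to the Gram matrix of three variable vectors, as in the proof of Lemma \ref{slice}. This gives a plane $\Pi$ of bounded determinant on which $Q_\x$ is non-singular, with $H_2(\Pi)\gg X^{-\ve}H_2(Q_\x)$. A line on the quadric with determinant at most $h$ meets $\Pi$ in a zero of norm $O(h)$, and each zero lies on two lines. By Lemma \ref{conic} there are $O(X^\ve(1+hH_2(Q_\x)^{-1/2}))$ such lines. Lines with $\det\ell>X^{3/5}$ therefore contribute $O(X^{3-\delta})$, by Lemma \ref{mom} again.

For the other lines we fix $\ell$ and count the $\x$ orthogonal to $\bQ(\ell)$. If $\bQ(\ell)$ spans three dimensions there are $O(X)$ of these. Otherwise it spans a line $\ell^*$, and there are $O(X+X^2/\det\ell^*)$. The second case is a proper closed condition on $\ell$. Indeed a line through an unramified point of $\bQ$ that avoids the rest of its fibre maps birationally onto a conic. Moreover each $\ell^*$ arises from at most four lines $\ell$. By Lemma \ref{lat}, the sum of $1/\det\ell^*$ over $\det\ell\le h$ is thus $O((h^{7/2})^{3/4})$. There are therefore $O(h^4X+h^{21/8}X^2)$ pairs $(\x,\ell)$ with $\det\ell\le h$. So lines with $\det\ell\le X^{3/5}$ contribute $O(X^{3-1/40})$. This proves Proposition \ref{P4}.

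\section{Derivation of Proposition \ref{P5}}

Write $A=\|Q\|$, $\D=\D_Q$ and $\beta=\beta(Q)$. In this section $O^*$ and $\ll^*$ conceal a factor $\beta^{O(1)}(AB)^\ve$. The required error term is $O^*(A^{(n-5)/4}B^{n-5/2})$. All singular values of $M$ lie in $[A/\beta,A]$.

\subsection*{Conics} Let $n=3$. We may assume that $Q$ is isotropic, since otherwise $N(Q;B)=c(Q)=0$. We parametrise its zeros, as Sofos \cite{Sofos} does. The role of the smallest zero was brought out by Heath-Brown \cite{conics}.

In a suitable basis of $\Z^3$ we have $Q(t\e_1+u_1\e_2+u_2\e_3)=ltu_1+G(\bu)$, with $l^2\mid\D$. Put
$$
\phi(\bu)=-G(\bu)\e_1+lu_1(u_1\e_2+u_2\e_3).
$$
For primitive $\bu$, the greatest common divisor $g(\bu)$ of the coordinates of $\phi(\bu)$ divides $\D$. Moreover $N(Q;B)$ is the number of primitive $\bu$ with $|\phi(\bu)|\le g(\bu)B$.

We detect the condition $g(\bu)=g$ by summing $\mu(d)$ over $gd\mid\phi(\bu)$. The primitive solutions of this congruence are partitioned among $O(|l\D^\ve|)$ lattices $\Gamma$ of index $gd$, one for each solution in $\PP^1(\Z/gd\Z)$, and $gd$ divides $\phi$ throughout $\Gamma$. Thus
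$$
N(Q;B)=\sum_{gd\mid\D}\mu(d)\sum_\Gamma\sum_{k\ge1}\mu(k)\,\#\{\mathbf 0\ne\bu\in\Gamma\cap k\Z^2:|\phi(\bu)|\le gB\}.
$$
Let $E(\bu)$ be the modulus of the component of $\phi(\bu)$ along the axis of the real cone $Q=0$. This is a definite quadratic form, and $E\le|\phi|\ll\beta^{1/2}E$. On the non-zero vectors of $\Gamma$ we have $E\gg gz(Q)\beta^{-1/2}\ge gA\beta^{-3/2}$. Also $\Gamma\cap k\Z^2\subseteq k'\Gamma$ for square-free $k$, where $k'=k/\gcd(k,\D)$.

In an $E$-reduced basis of $\Gamma\cap k\Z^2$, our region therefore has diameter $O(t/k')$, where $t=\beta(B/A)^{1/2}$. By Davenport's lemma, the inner count is the area divided by the determinant, with an error $O(\min\{t/k',(t/k')^2\})$. Summation gives $N(Q;B)=cB+O^*((B/A)^{1/2})$, with $c$ independent of $B$. The asymptotic formula for a fixed form \cite[Theorem 8]{circle} identifies $c$ as $c(Q)$.

\subsection*{The circle method} Let $n\ge4$. We use Heath-Brown's method \cite{circle}, following Browning \cite{Br} in keeping track of the coefficients. Let $w$ be a fixed smooth function supported in $1/2\le|\y|\le2$. For any $B>1$ put $P=A^{1/2}B$. By \cite[Theorems 1 and 2]{circle},
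\begin{equation}\label{delta}
\sum_{Q(\y)=0}w(\y/B)=\frac{1+O_N(P^{-N})}{P^2}\sum_{\bc\in\Z^n}\sum_{q\ll P}q^{-n}S_q(\bc)I_q(\bc),
\end{equation}
where
$$
S_q(\bc)=\sum_{\substack{a\bmod q\\(a,q)=1}}\sum_{\mathbf b\bmod q}e_q(aQ(\mathbf b)+\mathbf b.\bc),\quad
I_q(\bc)=B^n\!\int w(\y)h\Big(\frac qP,\frac{Q(\y)}A\Big)e_q(-B\bc.\y)\,d\y,
$$
and $h$ is the function defined there. Let $\gamma=3$, $4$ or $n/2+2$ according as $n=4$, $n=5$ or $n\ge6$. We claim that \eqref{delta} equals
\begin{equation}\label{smooth}
\sigma_w\fS B^{n-2}+O^*(P^{\gamma-2}+A^{(n-5)/4}B^{n-5/2}).
\end{equation}
Here $\sigma_w$ is the real density weighted by $w$, and $\fS=\sum_qq^{-n}S_q(\mathbf 0)=\prod_p\sigma_p$.

On the relevant range of $t$ we have $h(r,t)=\int p(\tau)e(\tau t)\,d\tau$, with $p(\tau)\ll_N(1+r|\tau|)^{-N}$ \cite[Lemma 17]{circle}. The integral $\int w(\y)e(\tau Q(\y)/A-\bu.\y)\,d\y$ is $O(\beta^{1/2}(1+|\tau|)^{-n/2})$, by Parseval's identity. It is $O_N(|\bu|^{-N})$ unless $|\tau|\gg|\bu|$, by partial integration. Hence
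\begin{equation}\label{I}
q^i\frac{\partial^iI_q(\bc)}{\partial q^i}\ll_N\beta^{1/2}B^n\Big(1+\frac{B|\bc|}q\Big)^{1-n/2}\Big(1+\frac{|\bc|}{A^{1/2}}\Big)^{-N}
\end{equation}
for $i=0$. The case $i=1$ follows in the same way after rescaling $\y$ by $q/P$, as in \cite[Lemma 14]{circle}. Since $|\nabla Q|/A\gg1/\beta$ on the support of $w$, \cite[Lemma 9]{circle} gives
\begin{equation}\label{I0}
I_q(\mathbf 0)=B^n\big(A\sigma_w+O(\beta^{O(1)}q/P)\big).
\end{equation}

The sum $S_q(\bc)$ is multiplicative in $q$. Cauchy's inequality gives
\begin{equation}\label{S}
|S_q(\bc)|\le q^{1+n/2}\kappa(q)^{1/2},\qquad\kappa(q)=\#\ker(M\bmod q)\le D_{n-1}(Q)\gcd(q,\D).
\end{equation}
We supplement this by evaluating Gauss sums. Let $Q^*$ be the adjoint form.
\begin{itemize}
\item If $n=5$ and $p\nmid2\D$, then $|S_p(\bc)|\le p^3$.
\item If $n=4$ and $p\nmid2\D$, then $S_{p^k}(\bc)$ is $(\frac\D p)^kp^{2k}$ times the Ramanujan sum $c_{p^k}(Q^*(\bc))$.
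\item If $n=4$ and $p\|\D$ is odd, the sum over $\mathbf b$ either vanishes for all $a$, or has the shape $\xi p^{2k+1/2}(\frac ap)e_{p^k}(\bar am)$, with $|\xi|=1$ and $\xi,m$ independent of $a$. Summing over $a$ gives $|S_{p^k}(\bc)|\le p^{3k}$.
\end{itemize}
In particular $S_q(\bc)\ll\beta q^3$ when $n=4$. Taking Euler products, and using \eqref{S} for all other prime powers, we find that
$$
\sum_q|S_q(\bc)|q^{-\gamma-\ve}\ll^*(1+|\bc|)^\ve,
$$
unless $n=4$ and $Q^*(\bc)=0$. With this exception, \eqref{I} shows that the terms with $\bc\ne\mathbf 0$ contribute
$$
\ll^*P^{-2}B^{n/2+1}A^{n/4+1/2}P^{\gamma-n/2-1}=P^{\gamma-2}.
$$
For $n\ge5$, \eqref{I0} and \eqref{S} show that $\bc=\mathbf 0$ gives the main term with an error $O^*(A^{-1}B^{n-2}P^{-1/2})$. This proves \eqref{smooth} for $n\ge5$.

Let $n=4$ and $Q^*(\bc)=0$. Then $S_q(\bc)/q^3$ is the convolution of the non-principal character $(\frac{4\D}\cdot)$ with a function $g$ satisfying $\sum_d|g(d)|d^{-\ve}\ll\beta A^\ve$. The bounds of P\'olya--Vinogradov and Burgess \cite{Bur} yield
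\begin{equation}\label{char}
\sum_{q\le t}q^{-3}S_q(\bc)\ll\beta(At)^\ve\min\{A^2,A^{3/4}t^{1/2}\}.
\end{equation}
For $\bc=\mathbf 0$ we use \eqref{I0} when $q\le AP^{1/2}$, and partial summation with \eqref{I} and \eqref{char} for larger $q$. This gives the main term with an error $O^*(B^2P^{-1/2})=O^*(A^{-1/4}B^{3/2})$.

If $\bc\ne\mathbf 0$, then $M^{-1}\bc$ is a rational zero of $Q$. Diagonalising over $\Z_p$ shows that it is $p$-integral at each odd $p\|\D$. Hence $2\D^\square M^{-1}\bc$ is integral, and $|\bc|\gg A\beta^{-2}$. By partial summation each such $\bc$ contributes $O^*(AB|\bc|^{-1}(|\bc|/A^{1/2})^{-7})$. The total is $O^*(A^{1/2}B)$, which completes the proof of \eqref{smooth}.

Finally we approximate the characteristic function of the punctured unit ball from above and below by sums of dyadic dilates of smooth weights, and apply M\"obius inversion. Scales below $1$ contribute $O^*(B)$, since $\sigma_w\fS\ll^*1$. Proposition \ref{P5} follows, because $P^{\gamma-2}\le A^{(n-5)/4}B^{n-5/2}$ when $B\ge A^{(n-1)/2}$.

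\section{The singular series}

It remains to prove Proposition \ref{P6}. Take $B$ to be a large power of $2\|Q\|$ in \eqref{all} and in Proposition \ref{P5}. This gives $c(Q)\ll\|Q\|^\ve H_2(Q)^{-1/2}$ for admissible $Q$. The assertion about sparse sets now follows from Lemma \ref{mom}, whether or not $\x$ is primitive.

Let $w\ge0$ be a fixed smooth function with compact support in $\R^n\setminus\{\mathbf 0\}$. Let $\psi$ be smooth and increasing, with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. For a small $\eta>0$ put
$$
W(\bu)=w(\bu)\sigma_\infty(Q_\bu)\psi(X^\eta|\D(\bu)|).
$$
The $j$th derivatives of $W$ are $O_j(X^{O((j+1)\eta)})$, and $\int W\to\int w\,\sigma_\infty(Q_\bu)\,d\bu$. Outside a sparse set, $w(\x/X)\sigma_\infty(Q_\x)=X^{-1}W(\x/X)$. Integrating first over $\x$, we also have
\begin{equation}\label{fub}
\int_{|\bu|\le1}\sigma_\infty(Q_\bu)\,d\bu=\frac{\omega\mathfrak J}{n-2},\qquad
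\E\sigma_p(Q_\x)=\int_{\Z_p^n}\frac{d\y}{|\bQ(\y)|_p}=\g_p\frac{1-p^{-n}}{1-p^{2-n}}.
\end{equation}
By positivity and a dyadic partition, it is enough to evaluate the sums weighted by $W(\x/X)$.

\subsection*{The case $n\ge4$} We will show that
\begin{equation}\label{avg4}
\sum_{\x\in\Z^n,\ Q_\x\text{ admissible}}W(\x/X)\fS(Q_\x)\sim\frac{\g\,\zeta(n-2)}{\zeta(n)}X^n\int W.
\end{equation}
This suffices, by \eqref{fub} and M\"obius inversion, since $c(kQ)=c(Q)$.

Let $\fS^\flat$ be the part of the singular series with $q\le X^{1/2}$ if $n\ge5$. If $n=4$, take instead the part with $q\le X^{7/4}$ and $q^\square\le X^{1/100}$. If $\beta(Q_\x)$ is at most a small fixed power of $X$, then $\fS-\fS^\flat\ll X^{-\delta}$. This follows from \eqref{S} when $n\ge5$, and from \eqref{char} and $S_q\ll\beta q^3$ when $n=4$. The remaining $\x$, which include the inadmissible ones, form a sparse set. For all non-singular $Q_\x$ we have $\kappa(q)\le D_2(Q_\x)\gcd(q,\D(\x))^{n-2}$, whence $\fS^\flat\ll X^{1+\ve}H_2(Q_\x)^{-1/2}$. If $\eta$ is small enough, Lemma \ref{mom} therefore allows us to replace $\fS$ by $\fS^\flat$ and to sum over all $\x$.

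By Poisson summation, a given $q$ now contributes
$$
\frac{X^n}{q^n}\sum_{\bv\in\Z^n}\widehat W(X\bv/q)\sum_{(a,q)=1}\#\{\y\bmod q:a\bQ(\y)\equiv\bv\}.
$$
The terms with $\bv=\mathbf 0$ give the right side of \eqref{avg4} in the limit. Indeed they are non-negative, and $\sum_{k\ge0}\varphi(p^k)\Pr(p^k\mid\bQ(\y))$ is the $p$-adic integral in \eqref{fub}. The terms with $|\bv|>qX^{O(\eta)-1}$ are negligible, which settles $n\ge5$. For $n=4$ the congruence has $O(q^\ve(q^\square)^4)$ solutions, since $\bQ$ is finite modulo each $p\nmid R$. So the non-zero frequencies contribute
$$
\ll X^{1/25+O(\eta)}\sum_{q\le X^{7/4}}q\ll X^{4-\delta}.
$$

\subsection*{The case $n=3$} Put $\tau_p(\x)=\sigma_p(Q_\x)/(1+p^{-1})$ if $p\nmid\x$, and $\tau_p(\x)=0$ otherwise. Then $c(Q_\x)=\sigma_\infty\prod_p\tau_p/(2\zeta(2))$ for primitive $\x$, and $\E\tau_p=\g_p(1-p^{-3})$ by \eqref{fub}. We must therefore show that
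\begin{equation}\label{avg3}
\Sigma:=\sum_\x W(\x/X)\prod_p\tau_p(\x)=2X^3\int W\prod_p\E\tau_p+o(X^3).
\end{equation}

Write $\chi_\x(p)$ for the symbol $\chi(p)$ attached to $Q_\x$. For $p\nmid R$ and $p\nmid\bv$, let $\lambda_\bv(p)+1$ be the number of $\F_p$-points in the fibre of $\bQ:\PP^2\to\PP^2$ above $\bv$. Put $\lambda_\bv(p)=0$ if $p\mid\bv$. Extend both functions multiplicatively to square-free integers coprime to $R$. For $p\nmid\x$ the conic $Q_\x=0$ has $p+1+p\chi_\x(p)$ points. Summing first over $\x$, for each point of $\PP^2(\F_p)$, we obtain the identity
\begin{equation}\label{ft}
\sum_{\x\bmod p}\chi_\x(p)e_p(\bv.\x)=p\lambda_\bv(p).
\end{equation}

\begin{lemma}\label{artin}
There is a $\delta>0$ such that, whenever $R\mid L$ and $L\le V\le U\le V^4$,
$$
\sum_{0<|\bv|\le V}\max_{t\le U}\Big|\sum_{f\le t,\ (f,L)=1}\mu^2(f)\lambda_\bv(f)\Big|\ll V^{3-\delta}U.
$$
\end{lemma}

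\begin{proof}
Let $G_0\subseteq G\subseteq S_4$ be the geometric and arithmetic monodromy groups of the quartic cover $\bQ$, and let $k_0$ be the field of constants of its Galois closure. Decompose the permutation representation of $G$ as $1\oplus\bigoplus_i\rho_i$, with each $\rho_i$ irreducible. Since $G_0$ is transitive, no $\rho_i$ is trivial on $G_0$.

By Hilbert's irreducibility theorem \cite[\S13.1]{Serre}, the fibre above $\bv$ is \'etale with Galois group $G$ for all but $O(V^{5/2+\ve})$ vectors. It then gives non-trivial irreducible Artin representations $\rho_{i,\bv}$ of conductor $V^{O(1)}$. The Dirichlet series of our inner sum is $\prod_iL(s,\rho_{i,\bv})$, times a factor that is holomorphic and $O(V^\ve)$ for $\Re s\ge3/4$. Irreducible representations of subgroups of $S_4$ are monomial, of dimension at most $3$. So these $L$-functions are cuspidal automorphic, by class field theory, quadratic induction and cubic induction \cite{JPSS}.

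Any given representation $\rho$ occurs as $\rho_{i,\bv}$ for only $O(V^{5/2+\ve})$ vectors, uniformly in $\rho$. To see this, let $p$ be a large prime that splits in $k_0$. By the Chebotarev theorem over $\F_p$, every value of the character of $\rho_i$ on $G_0$ is the trace of Frobenius for $\gg p^3$ unramified classes $\bv$ modulo $p$. There are at least two such values, so $\rho$ excludes $\gg p^3$ classes. The large sieve gives the claim.

We now invoke the density theorem of Kowalski and Michel \cite[Theorem 2]{KM}. It concerns $V^{O(1)}$ distinct cuspidal representations of $\mathrm{GL}_m$ over $\Q$, with conductors $V^{O(1)}$ and a fixed infinite component, which satisfy the Ramanujan conjecture. For $\alpha\ge3/4$ and $T\ge2$, their $L$-functions have a total of $O(T^{O(1)}V^{O(1-\alpha)})$ zeros with $\Re s\ge\alpha$ and $|\Im s|\le T$. Our representations fall into $O(1)$ such families. So for a small fixed $\delta_1>0$, only $O(V^{1/4})$ of them have a zero with $\Re s\ge1-\delta_1$ and $|\Im s|\le2V^{\delta_1}$. These account for $O(V^{11/4+\ve})$ vectors $\bv$, which we treat trivially.

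For all other $\bv$, the Borel--Carath\'eodory and three circles theorems give $L(s,\rho_{i,\bv})\ll V^\ve$ for $\Re s\ge1-\delta_1/2$ and $|\Im s|\le V^{\delta_1}$. Perron's formula then bounds the inner sum by $O(UV^{\ve-\delta_1/2})$.
\end{proof}

Returning to \eqref{avg3}, write $|\D(\x)|=sm$, where $s$ is the part supported on the primes with $p\mid R$ or $p^2\mid\D(\x)$. By Proposition \ref{P2} and our bound for sparse sets, we may restrict to $s\le X^\eta$. For each possible $s$, put $\phi_s(\x)=\prod_{p\mid Rs}\tau_p(\x)$ if $\D(\x)$ and $s$ have the same valuation at every $p\mid Rs$, and $\phi_s(\x)=0$ otherwise. The size and period of $\phi_s$ are $O(s^{O(1)})$.

For $p\nmid Rs$ we have $\tau_p=1$ if $p\nmid m$, and $\tau_p=(1+\chi_\x(p))p/(p+1)$ if $p\mid m$. If $W(\x/X)\phi_s(\x)\ne0$, the conic is soluble over $\R$ and at every $p\mid Rs$. Hilbert reciprocity then gives $\chi_\x(m)=1$. Choose a smooth function $\Phi$ with $\Phi(t)+\Phi(1/t)=1$, and $\Phi(t)=1$ for $t\le1/2$. Pairing $d$ with $m/d$ yields
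$$
\sum_{d\mid m}\chi_\x(d)=2\sum_{d\mid m}\chi_\x(d)\Phi(d/\sqrt m).
$$
Let $\xi_p(\x)$ be $0$, $-1/(p+1)$ or $-1$, according as the valuation of $\D(\x)$ at $p$ is $0$, $1$ or larger. Put $\xi_k=\prod_{p\mid k}\xi_p$. The sum $\sum_k\xi_k$ detects that $m$ is square-free, and supplies the factors $p/(p+1)$. Hence
$$
\Sigma=2\sum_{s\le X^\eta}\sum_{k,d}\sum_\x W(\x/X)\phi_s(\x)\xi_k(\x)\chi_\x(d)\,\Phi\Big(\frac{d\sqrt s}{|\D(\x)|^{1/2}}\Big)+o(X^3),
$$
with $k$ and $d$ square-free and coprime to $Rs$.

Fix a small $\eta'>0$, and take $\eta$ small in terms of $\eta'$. If $k>X^{\eta'}$, then either $|\xi_k(\x)|\le X^{-\eta'/2}$ or $\D(\x)^\square>X^{\eta'}$. By Proposition \ref{P2} we may therefore restrict to $k\le X^{\eta'}$.

Write $d=d_0f$, with $d_0\mid k$ and $(f,k)=1$. The function $\phi_s(\x)\xi_k(\x)\chi_\x(d_0)$ has a period $L=(Rsk)^{O(1)}$, and is invariant under multiplication of $\x$ by units modulo $L$. Let $a(\bv)\ll X^{O(\eta)}$ be its normalised Fourier coefficients. By Poisson summation and \eqref{ft}, the sum over $\x$ is
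$$
X^3\sum_{\bv\in\Z^3}a(\bv)\frac{\lambda_\bv(f)}{f^2}\widehat{W_f}\Big(\frac{X\bv}{Lf}\Big),\qquad
W_f(\bu)=W(\bu)\Phi\Big(\frac{d_0f\sqrt s}{X^{3/2}|\D(\bu)|^{1/2}}\Big).
$$

Consider the terms with $\bv\ne\mathbf 0$ and $U/2<f\le U\ll X^{3/2}$. We may assume that $|\bv|\le V=UX^{O(\eta')-1}$. A trivial estimate gives $O(X^{O(\eta')}U^2)$, which is acceptable for $U\le X^{7/5}$. For larger $U$, note that $\widehat{W_f}(X\bv/(Lf))$ has size and total variation $O(X^{O(\eta')})$ as a function of $f$. Partial summation and Lemma \ref{artin} then give $O(X^{O(\eta')}U^2V^{-\delta})$. If $\eta'$ is small, this is $o(X^3)$ even after summing over $s,k,d_0$ and $U$.

For $\bv=\mathbf 0$ only $f=1$ survives, and then $W_f=W$. Since $\E|\xi_p|\ll p^{-2}$, we may complete the sum over $k$. We obtain
$$
\Sigma=2X^3\int W\sum_{s\le X^\eta}\E\phi_s\prod_{p\nmid Rs}\Big(1+\E\big[\xi_p(1+\chi_\x(p))\big]\Big)+o(X^3).
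$$
By \eqref{ft} we have $\E\chi_\x(p)=0$. The factor at $p$ is therefore
$$
\E\big[(1+\xi_p)(1+\chi_\x(p))\big]=\E\big[\tau_p1_{p^2\nmid\D(\x)}\big].
$$
Both this and $\E\tau_p$ are $1+O(p^{-2})$, so the sum over $s$ converges to $\prod_p\E\tau_p$. This establishes \eqref{avg3}, and completes the proofs of Proposition \ref{P6} and Theorem \ref{main}.

\end{document}
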